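\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}

\begin{document}

\title[Blobbed topological recursion of HOMFLY-PT invariants]{Blobbed topological recursion of coloured HOMFLY-PT invariants: the blobs cannot be removed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture going back to Aganagic and Vafa says that topological recursion on the augmentation curve of a knot generates its coloured HOMFLY-PT invariants. It is a theorem for torus knots. We prove that it is false for the figure-eight knot, in every framing and for every choice of the annulus kernel. It also fails for all amphichiral knots with non-trivial Alexander polynomial and for all but finitely many twist knots. The proof rests on an identity which exchanges $x$ and $y$ and expresses the amplitudes through the Kontsevich integral. The same identity shows that the amplitudes of every knot with non-zero framing obey blobbed topological recursion in all genera, as formal series in the 't~Hooft parameter.
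\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Overview}

This paper answers, in the negative, the question whether topological recursion computes the coloured HOMFLY-PT invariants of an arbitrary knot. These invariants can be arranged into open string amplitudes $\omega_{g,n}$ of genus $g$ with $n$ boundaries \cite{OV}. Aganagic and Vafa \cite{AV} proposed that each knot has its own mirror curve, whose B-model reproduces them. The curve is expected to be the augmentation curve of knot contact homology \cite{AENV}. For toric branes the B-model is topological recursion \cite{EO,BKMP}.

Brini, Eynard and Mari\~no \cite{BEM} found a spectral curve for torus knots, and their recursion was proved in \cite{DKPSS}. Gu, Jockers, Klemm and Soroush \cite{GJKS} then formulated a recursion on the augmentation curve itself, with the annulus amplitude as second input. They tested it on torus knots and argued that it should apply to every knot once its annulus kernel is known. Hock and Shadrin \cite{HS1} have recently proved a version of this recursion for all torus knots. To our knowledge the conjecture has not been decided for any hyperbolic knot. One obstacle is that the annulus kernel of such a knot is not known in closed form.

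We borrow our method from the work of Hock and Wulkenhaar \cite{HW} on the quartic Kontsevich model. They control the genus-0 differentials of that model by one identity for an involution which exchanges $x$ and $y$. The identity has two effects. Regularity on the exchanged side forces the loop equations at the ramification points. In addition, a pole of $\omega_{0,2}$ away from the diagonal is handed on to the higher differentials. No residue at a ramification point can create such poles, so the recursion becomes blobbed in the sense of \cite{BS}.

Both effects occur for knots. The exchanged side is now the Kontsevich integral. The additional poles of $\omega_{0,2}$ lie, to leading order, on diagonals shifted by the roots of the Alexander polynomial. We show that they survive in $\omega_{0,3}$ unless the two-loop part of the Kontsevich integral cancels them, and that this can happen in at most one framing. The argument needs neither the augmentation curve nor a closed formula for the annulus kernel.

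The general form of the exchange identity is the $x$-$y$ swap of \cite{BCGLS,ABDKS1}, with logarithmic terms as in \cite{ABDKS3}. The multi-trace form of the Kontsevich integral was used by Garoufalidis and Mari\~no \cite{GM}. Combined with \cite{Bo}, it should give another route to our loop equations. A different link between annuli, augmentations and the Alexander polynomial is due to Diogo and Ekholm \cite{DE}. The $\mathrm{SL}_2$ conjecture of Borot and Eynard \cite{BE}, treated for the figure-eight knot in \cite{HS2}, is a separate statement and is not affected by our result.

\subsection{Statement of the result}

Let $K\subset S^3$ be a knot with framing $f\in\Z$. Let $\Delta$ be its Alexander polynomial, with $\Delta(\mu)=\Delta(\mu^{-1})$ and $\Delta(1)=1$. Put $q=e^\hbar$ and $a=e^t$.

For a partition $\lambda$ let $H_\lambda$ be the coloured HOMFLY-PT invariant. It is a Laurent polynomial in $a^{1/2}$ over $\Q(q^{1/2})$ and specialises at $t=N\hbar$ to the quantum $\mathfrak{gl}_N$ invariant. The zero-framed unknot gives the quantum dimension. One unit of framing contributes $\exp\frac{\hbar}{2}(|\lambda+\rho|^2-|\rho|^2)$, where $\rho_i=\frac{N+1}{2}-i$.

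Define a linear form on symmetric functions by $\langle\chi_\lambda\rangle=H_\lambda$, where $\chi_\lambda$ is the Schur function. The cumulants of the power sums have an expansion
\[
\langle p_{k_1};\dots;p_{k_n}\rangle=\sum_{g\ge0}\hbar^{2g-2+n}\,W_g(k_1,\dots,k_n),\qquad W_g\in\Q[a^{\pm1/2}].
\]
With $X=e^{-x}$ the amplitudes are
\begin{equation}\label{amp}
\omega_{g,n}=\sum_{k_1,\dots,k_n\ge1}W_g(k)\prod_{j=1}^nX_j^{k_j}dx_j
+\delta_{g,0}\delta_{n,1}\frac t2\,dx_1+\delta_{g,0}\delta_{n,2}\frac{dX_1\,dX_2}{(X_1-X_2)^2}.
\end{equation}

The Kontsevich integral provides symmetric power series $S_{g,n}(y_1,\dots,y_n)$, recalled in Proposition~\ref{KI}. Let $m_0$ be the formal measure
\[
\int\varphi\,dm_0=\int_{-t/2}^{t/2}\frac{\hbar\partial_y/2}{\sinh(\hbar\partial_y/2)}\,\varphi(y)\,dy .
\]
The dual differentials are defined by
\begin{align}
\sum_g\hbar^{2g}\omega^\vee_{g,n}&=\delta_{n,1}\,dy_1\int\frac{dm_0(y')}{y_1-y'}+\delta_{n,2}\frac{dy_1\,dy_2}{(y_1-y_2)^2}\label{dual}\\
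&\quad+d_1\cdots d_n\sum_{g,l\ge0}\frac{\hbar^{2g}}{l!}\int S_{g,n+l}(y_1,\dots,y_n,\,\cdot\,)\,dm_0^{\otimes l}.\nonumber
\end{align}
The sum over $l$ converges $t$-adically. We define the function $x(y)$ by $\omega^\vee_{0,1}=x(y)\,dy$. Then
\begin{equation}\label{curve}
x(y)=\log\frac{y+t/2}{y-t/2}+fy+\xi(y),\qquad \xi\in t\,\Q[[t,y]].
\end{equation}
Over the field $\Q((t))$ the function $X=e^{-x(y)}$ is a local coordinate at $y=t/2$. We use it to regard \eqref{amp} as germs in $y$.

\begin{definition}[exchange identity]
Put $\omega^\vee_l=\sum_g\hbar^{2g-2+l}\omega^\vee_{g,l}$. Write $\int_j$ for the integral from $y_j-k_j\hbar/2$ to $y_j+k_j\hbar/2$, expanded in $\hbar$. For $J\subset\{1,\dots,n\}$ let
\[
E_J=\prod_{j\in J}\frac{e^{-k_jx(y_j)}dy_j}{k_j\hbar}\;
\exp\Big(\sum_{l\ge1}\frac1{l!}\sum_{j_1,\dots,j_l\in J}\int_{j_1}\!\cdots\int_{j_l}\omega^\vee_l\Big),
\]
where the double pole of $\omega^\vee_2$ is left out if $j_1=j_2$. Let $\W_n=\sum_g\hbar^{2g-2+n}\W_{g,n}$ be the connected part of $E_{\{1,\dots,n\}}$. The exchange identity is
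\begin{equation}\label{exch}
\omega_{g,n}=(-1)^n\prod_{j=1}^n\Big(\sum_{r\ge0}\Big({-}d_j\frac1{dx_j}\Big)^r[k_j^r]\Big)\W_{g,n},\qquad 2g-2+n>0 .
\end{equation}
\end{definition}

For $(g,n)=(0,3)$ and $\{j,k,l\}=\{1,2,3\}$ it reads
\begin{equation}\label{pants}
\omega_{0,3}+\omega^\vee_{0,3}=\sum_{j=1}^3d_j\Big(\frac{\omega^\vee_{0,2}(y_j,y_k)\,\omega^\vee_{0,2}(y_j,y_l)}{dx(y_j)\,dy_j}\Big).
\end{equation}
Each summand has the form of the right-hand side of the involution identity of \cite{HW} for $\omega_{0,3}$.

\begin{theorem}\label{thmA}
For every framed knot one has $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=\omega^\vee_{0,2}$, and the exchange identity holds.

If $f\ne0$, then $dx$ has exactly two zeros $\beta_\pm=\pm\sqrt{t/f}+O(t)$ in the formal disc around $y=0$. They are simple, and they are the only poles in that disc of the $\omega_{g,n}$ with $2g-2+n>0$. If $\sigma$ is the local involution at $\beta_\pm$, then
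\begin{align*}
\omega_{g,n+1}(y,I)+\omega_{g,n+1}(\sigma y,I)&=O(dx),\\
\omega_{g-1,n+2}(y,\sigma y,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,|I_1|+1}(y,I_1)\,\omega_{g_2,|I_2|+1}(\sigma y,I_2)&=O(dx^2).
\end{align*}
That is, the amplitudes obey blobbed topological recursion.
\end{theorem}

The second theorem shows that no choice of further ramification points can absorb the blobs. Call a framing \emph{admissible} if the matrix $W_0(k_1,k_2,k_3)$, with rows $k_1$ and columns $(k_2,k_3)$, has finite rank over $\Q(a^{1/2})$. Topological recursion for generic $a$ requires an admissible framing, whatever the compact curve and the kernel are (Lemma~\ref{rank}).

Let $J_n$ be the zero-framed coloured Jones polynomial of the $n$-dimensional representation, normalised to $1$ on the unknot. At fixed $\mu=q^n$ it has the expansion \cite{BG,Ro}
\begin{equation}\label{MMR}
J_n=\frac1{\Delta(\mu)}+\hbar\,\frac{P_1(\mu)}{\Delta(\mu)^3}+O(\hbar^2),
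\end{equation}
with a Laurent polynomial $P_1$.

\begin{theorem}\label{thmB}
Let $K$ be a knot with $\Delta\ne1$.
\begin{enumerate}
\item[(a)] The framing $0$ is not admissible, and at most one framing is.
\item[(b)] If $K$ is amphichiral, then no framing is admissible.
\item[(c)] If $f$ is admissible and $\mu$ is a simple root of $\Delta$, then
\[
f\,P_1(\mu)=2\,\big(\mu\,\Delta'(\mu)\big)^2 .
\]
\end{enumerate}
\end{theorem}

Let $K_p$ be the twist knot with $p$ full twists, so that $K_1=3_1$, $K_{-1}=4_1$ and $K_2=5_2$.

\begin{corollary}\label{cor}
Let $K$ be amphichiral with $\Delta\neq 1$, or let $K=K_p$ where $p+1$ does not divide $12$. For every framing and every transcendental value of $a$, the amplitude $\omega_{0,3}$ is not given by topological recursion on any spectral curve with finitely many ramification points. In particular, the conjecture of \cite{GJKS} is false for the figure-eight knot.
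\end{corollary}

\section{Proof of Theorem~\ref{thmA}}

\subsection{Tools and conventions}

We write $y_{ij}=y_i-y_j$ and $A(y)=\Delta(e^y)$. The following proposition collects known facts on the Kontsevich integral in the form that we need.

\begin{proposition}\label{KI}
There are symmetric, even and translation invariant series $S_{g,n}\in\Q[[y_1,\dots,y_n]]$, $(g,n)\neq(0,1)$, which depend only on the unframed knot and have the following property. Put $S_{0,1}=fy^2/2$ and
\[
\mathsf S(m)=\sum_{g\ge0,\,n\ge1}\frac{\hbar^{2g-2}}{n!}\int S_{g,n}\,dm^{\otimes n},\qquad
\Psi(y)=\prod_{i<j}y_{ij}\;\exp\mathsf S\Big(\hbar\sum_{i=1}^N\delta_{y_i}\Big).
\]
Then $H_\lambda|_{t=N\hbar}=\Psi(\hbar(\lambda+\rho))/\Psi(\hbar\rho)$ whenever $\lambda$ has at most $N$ rows. Moreover,
\begin{equation}\label{loops}
S_{0,2}=\log\frac{\sinh(y_{12}/2)}{(y_{12}/2)\,A(y_{12})},\qquad
S_{0,3}=\frac{\Theta(y_1,y_2,y_3)}{A(y_{12})A(y_{23})A(y_{13})},
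\end{equation}
where $\Theta$ is a Laurent polynomial in the $e^{y_{ij}}$.
\end{proposition}

\begin{proof}
The framing factor is explicit, so take $f=0$. The quantum invariant is the $\mathfrak{gl}_N$ weight of the Kontsevich integral $Z(K)$ \cite{LM}. Write $Z(K)$ as the image, under the wheeling map, of a series $Z'$ of uni-trivalent diagrams. The weight system turns wheeling into the Duflo isomorphism \cite{BGRT}. Hence the invariant is $\dim V_\lambda$ times the weight of $Z'$ evaluated at the diagonal matrix $\lambda+\rho$.

The series $Z'$ is the exponential of a sum of connected diagrams. Each has at least one loop, because the framing is zero. The weight of such a diagram is a signed sum over its thickenings to surfaces whose boundary components carry indices in $\{1,\dots,N\}$. A leg on an edge between the indices $i$ and $j$ gives the difference of the $i$th and $j$th entries. A diagram with $r$ legs that thickens to genus $g$ with $n$ boundaries has degree $2g-2+n+r$. Absorbing $\hbar^r$ into the entries gives the stated form and translation invariance. Reversing a thickening changes its sign by $(-1)^r$, which gives evenness. The formula for $H_\lambda$ follows from Weyl's dimension formula and $H_\emptyset=1$.

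Gluing a wheel to diagrams with loops produces at least three loops. So $S_{0,2}$ and $S_{0,3}$ come from the one-loop and two-loop parts of $Z(K)$ itself. The one-loop part is a series of wheels with generating function $\frac12\log\frac{\sinh(y/2)}{(y/2)A(y)}$ \cite{BG,BLT}. The two-loop part is a finite sum of theta graphs whose edges carry Laurent polynomials in $e^y$ divided by $A(y)$ \cite{Kr,GK}; see also \cite{Oh}. This gives \eqref{loops}.
\end{proof}

We also quote a local property of the $x$-$y$ swap. It is used for Theorem~\ref{thmA}, but not for Theorem~\ref{thmB}.

\begin{theorem}[{\cite{ABDKS1}, see also \cite[Sections 3 and 4]{ABDKS2}}]\label{swap}
Let $\omega^\vee_{g,n}$, $(g,n)\neq(0,1)$, be symmetric meromorphic differentials without poles on the diagonals, except for the double pole of $\omega^\vee_{0,2}$ with biresidue $1$. Then the right-hand sides of \eqref{exch} have no poles on the diagonals. Suppose that $\beta$ is a simple zero of $dx$ at which $y$ is a local coordinate and all $\omega^\vee_{g,n}$ are holomorphic. Then these right-hand sides, together with $y\,dx$ and $\omega^\vee_{0,2}$, satisfy the linear and quadratic loop equations at $\beta$.
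\end{theorem}

For given $(g,n)$ these are algebraic identities between finitely many Taylor coefficients. They therefore hold over any field of characteristic zero.

Finally, the connected part $\W_n$ is a sum over connected hypergraphs on $n$ vertices. A hyperedge $\omega^\vee_{g,l}$ is of order $\hbar^{2g-2+2l}$, and each of its legs carries a factor $k_j$. This shows that $\W_n$ has the expansion stated in the definition, and that $\W_{g,n}$ is polynomial in the $k_j$ for $(g,n)\ne(0,1)$. The first terms are $\W_{0,1}=dy_1/k_1$, $\W_{0,2}=\omega^\vee_{0,2}$ and
\begin{equation}\label{W03}
\W_{0,3}=\omega^\vee_{0,3}+\sum_{j=1}^3k_j\,\frac{\omega^\vee_{0,2}(y_j,y_k)\,\omega^\vee_{0,2}(y_j,y_l)}{dy_j}.
\end{equation}

\subsection{Cumulants as residues}

\begin{lemma}\label{res}
For positive integers $k_1,\dots,k_n$,
\[
W_g(k_1,\dots,k_n)=\Res_{y_n\to t/2}\cdots\Res_{y_1\to t/2}\;\prod_{j=1}^nX_j^{-k_j}\;\W_{g,n}.
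\]
\end{lemma}

\begin{proof}
First let $t=N\hbar$, so that $m_0=\hbar\sum_i\delta_{\hbar\rho_i}$. In $N$ variables $p_k\chi_\lambda=\sum_i\chi_{\lambda+ke_i}$, where $\chi_\lambda$ is extended antisymmetrically in $\lambda+\rho$. Since $\Psi$ is antisymmetric,
\[
\langle p_{k_1}\cdots p_{k_n}\rangle=\frac{D_{k_1}\cdots D_{k_n}\Psi}{\Psi}(\hbar\rho),\qquad D_k=\sum_{i=1}^Ne^{k\hbar\,\partial/\partial y_i}.
\]
Let $V=\prod_{i<j}y_{ij}$, and let $\Phi$ be a power series in the moments of $m=\hbar\sum_i\delta_{y_i}$. With $y^\pm=y\pm k\hbar/2$ we have
\begin{equation}\label{step}
V^{-1}D_kV\,\Phi(m)=\oint\frac{dy}{k\hbar}\,
\exp\Big(\frac1\hbar\int_{y^-}^{y^+}\!dy'\!\int\frac{dm(y'')}{y'-y''}\Big)\,
\Phi\big(m+\hbar\delta_{y^+}-\hbar\delta_{y^-}\big).
\end{equation}
Here $\oint$ takes the coefficient of $y^{-1}$ after the exponential is expanded at large $y$. Indeed, the exponential equals $\prod_i(y^+-y_i)/(y^--y_i)$, and the residues at $y^-=y_i$ are the $N$ terms of $D_k$.

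The right-hand side of \eqref{step} is again a power series in the moments, so we can iterate. The shift of $m$ in step $i$ adds $\int_i\int_j dy\,dy'/(y-y')^2$ to the exponent in every later step $j$. Taylor's formula for $\mathsf S$ at $m_0$ supplies the second line of \eqref{dual}. We obtain
\begin{equation}\label{moments}
\Big\langle\prod_{j\in J}p_{k_j}\Big\rangle=\oint\cdots\oint\;\prod_{j\in J}e^{k_jx(y_j)}\,E_J,
\end{equation}
expanded in the region $|t|,|\hbar|\ll|y_1|\ll\dots\ll|y_n|$. After multiplication by a power of $\hbar$, both sides lie in $\Q[[t,\hbar]]$. They agree at $t=N\hbar$ for every $N$, so they are equal. Taking connected parts replaces the moment by the cumulant and $E_J$ by $\W_n$.

The only factors of the integrand that can be singular at $y_j=\pm t/2$ come from the first term of \eqref{dual}. By telescoping, each has the form
\begin{equation}\label{tele}
\prod_{i=1}^{k}\frac{y+\frac t2+\hbar\,(i-\frac{k+1}2)}{y-\frac t2+\hbar\,(i-\frac{k+1}2)} .
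\end{equation}
At each order in $\hbar$ this has a pole only at $y=t/2$. So the innermost integral in \eqref{moments} is the residue at $y_1=t/2$. Taking it turns the poles at $y_j=y_1$ into poles at $y_j=t/2$, and we continue with $y_2,\dots,y_n$.
\end{proof}

\subsection{Absence of poles at $y=\pm t/2$}

Let $2g-2+n>0$, and let $\Omega_{g,n}$ be the right-hand side of \eqref{exch}. For a meromorphic form $\eta$ and $k\in\Z$, integration by parts gives
\begin{equation}\label{parts}
\Res X^{-k}\,k\,\eta=-\Res X^{-k}\,d\Big(\frac{\eta}{dx}\Big).
\end{equation}

\begin{lemma}\label{reg}
The form $\Omega_{g,n}$ has no pole at $y_j=\pm t/2$.
\end{lemma}

\begin{proof}
Take $j=1$ and keep the other variables generic. If $k_1=-k$ is a negative integer, then the factor \eqref{tele} in $X_1^{-k_1}\W_n$ is replaced by its inverse, which has no pole at $t/2$. By \eqref{parts}, $\Res_{y_1\to t/2}X_1^k\,\Omega_{g,n}=0$ for all $k\ge1$. This also holds for $k=0$, because every term of $\Omega_{g,n}$ is exact in $y_1$. Since $X_1$ is a local coordinate, there is no pole at $t/2$. At $-t/2$ the same argument applies with $k_1>0$ and the local coordinate $1/X_1$.
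\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thmA}}

Lemma~\ref{res} gives $W_0(k)=\frac1k\Res X^{-k}dy=[X^k]\,y$. Hence $\omega_{0,1}=y\,dx$.

The difference $\omega^\vee_{0,2}-dX_1dX_2/(X_1-X_2)^2$ is holomorphic at $X_1=X_2=0$. The subtracted term does not contribute to the residue in Lemma~\ref{res}. Hence $\omega_{0,2}=\omega^\vee_{0,2}$.

Now let $2g-2+n>0$. By \eqref{curve},
\begin{equation}\label{P}
x'(y)=\frac{R(y)}{y^2-t^2/4},\qquad R(y)=\big(f+\xi'(y)\big)\big(y^2-t^2/4\big)-t .
\end{equation}
So $\Omega_{g,n}/(dy_1\cdots dy_n)$ is an element of $\Q[[t,y_1,\dots,y_n]]$ divided by powers of $R(y_j)$, $y_j\pm t/2$ and $y_{ij}$. Lemma~\ref{reg} removes the second kind of denominator, and Theorem~\ref{swap} removes the third.

For $\Omega_{0,3}$ the last step can be checked directly. Put $u(y)=\omega^\vee_{0,2}(y,y_3)/(dx(y)\,dy_3)$. Up to regular terms, the right-hand side of \eqref{pants} near $y_1=y_2$ has the coefficient
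\[
\frac{u'(y_1)+u'(y_2)}{y_{12}^2}-2\,\frac{u(y_1)-u(y_2)}{y_{12}^3},
\]
and this is regular by Taylor's formula.

Thus $\Omega_{g,n}$ is holomorphic at $X_1=\dots=X_n=0$. By Lemma~\ref{res} and \eqref{parts}, its Taylor coefficients there are those of \eqref{amp}; the sign $(-1)^n$ comes from $dx=-dX/X$. This proves \eqref{exch}, and \eqref{W03} gives \eqref{pants}.

Let $f\ne0$. By Weierstrass preparation, $R$ is a unit times a quadratic polynomial in $y$, with the distinct roots $\beta_\pm=\pm\sqrt{t/f}+O(t)$. Every series in $\Q[[t,y]]$ converges $t$-adically at these points. They differ from $\pm t/2$, so all dual differentials are holomorphic there. Theorem~\ref{swap} now gives the loop equations. \hfill$\square$

\section{Proof of Theorem~\ref{thmB}}

\subsection{Residue formulae have finite rank}

The \emph{rank} of a power series in three variables is the rank of its coefficient matrix, with the first exponent as row index and the other two as column index. It is unchanged by a change of local coordinate in one variable. It is also unchanged by multiplication with a non-zero series in one variable.

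\begin{lemma}\label{rank}
Suppose that, for some value of $a$, the amplitude $\omega_{0,3}$ is the expansion at a point of a Riemann surface of
\begin{equation}\label{TR}
\sum_{i=1}^r\Res_{z\to\beta_i}\mathcal K_i(z_1,z)\,\mathcal R_i(z;z_2,z_3).
\end{equation}
Here $\mathcal K_i$ and $\mathcal R_i$ are meromorphic, and the points $\beta_1,\dots,\beta_r$ do not depend on $z_1,z_2,z_3$. Then $\omega_{0,3}$ has finite rank at this value of $a$. If $a$ is transcendental, then the framing is admissible.
\end{lemma}

\begin{proof}
Only finitely many Laurent coefficients of $\mathcal K_i$ and $\mathcal R_i$ at $z=\beta_i$ enter the residue. So \eqref{TR} is a finite sum of products of a form in $z_1$ and a form in $(z_2,z_3)$. The minors of $W_0(k_1,k_2,k_3)$ lie in $\Q[a^{\pm1/2}]$. A minor which vanishes at a transcendental $a$ therefore vanishes identically.
\end{proof}

Topological recursion has the form \eqref{TR}, with $\mathcal K_i$ the recursion kernel and
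\[
\mathcal R_i=B(z,z_2)B(\sigma_iz,z_3)+B(z,z_3)B(\sigma_iz,z_2).
\]
Nothing is assumed about $B$, so the calibrated kernels of \cite{GJKS} are included. Ramification points of higher order are included as well.

\begin{lemma}\label{nopole}
Let $F$ be meromorphic on $\C^3$ and holomorphic at the origin, with a Taylor series of finite rank. Then $F$ has no pole along any plane $y_{12}=\alpha$.
\end{lemma}

\begin{proof}
Write $F=F(u,v)$ with $u=y_1$ and $v=(y_2,y_3)$. By the Cauchy--Binet formula, the determinants $\det F(u_i,v_j)$ of sufficiently large size vanish for all points near the origin. Choose a non-zero one of maximal size, and border it by a variable row and column. This gives $F(u,v)=\sum_{i,j}c_{ij}F(u,v_j)F(u_i,v)$ near the origin, hence on $\C^3$. Every component of the polar set of the right-hand side is independent of $u$ or of $v$.
\end{proof}

\subsection{The limit $t\to0$}

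Put
\[
\psi(y)=\frac12\coth\frac y2-\frac{A'(y)}{A(y)},\qquad b=-\psi',\qquad
C=\sum_{j=1}^3\psi(y_{jk})\,\psi(y_{jl}).
\]
The function $\psi$ is odd and has only simple poles. Its residue is $1$ at each point of $2\pi i\Z$, and $-m$ at a zero of $A$ of order $m$. The two sets are disjoint because $\Delta(1)=1$.

\begin{proposition}\label{limit}
If $f$ is admissible, then the following function has finite rank:
\[
F_f=\partial_1\partial_2\partial_3\,(C-fS_{0,3})\quad\text{if }f\ne0,\qquad
F_0=\sum_{j=1}^3\partial_j\,\frac{b(y_{jk})\,b(y_{jl})}{b(y_j)}\quad\text{if }f=0 .
\]
\end{proposition}

\begin{proof}
Write $\omega_{0,3}=w\,dy_1dy_2dy_3$. By assumption, the Taylor series of $w$ at $y_j=t/2$ has finite rank over $\Q((t))$.

Suppose that $G\in\Q[[t,y_1,y_2,y_3]]$ has this property. Its Taylor coefficients at $y_j=t/2$ lie in $\Q[[t]]$, and modulo $t$ they are the Taylor coefficients of $G|_{t=0}$ at the origin. Vanishing minors stay zero under this reduction. So $G|_{t=0}$ has finite rank.

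At $t=0$, equations \eqref{dual} and \eqref{loops} give
\[
\omega^\vee_{0,2}=b(y_{12})\,dy_1dy_2,\qquad \omega^\vee_{0,3}=d_1d_2d_3S_{0,3}.
\]

Let $f\ne0$ and take $G=w\prod_jR(y_j)^2$. This is a power series by \eqref{pants} and \eqref{P}. At $t=0$ we have $R=fy^2$ and $1/x'=1/f$. Moreover,
\[
\partial_1\big(b(y_{12})b(y_{13})\big)=\partial_1\partial_2\partial_3\big(\psi(y_{12})\psi(y_{13})\big).
\]
Hence \eqref{pants} gives $G|_{t=0}=f^5(y_1y_2y_3)^4F_f$.

Let $f=0$. We have $\xi=t\,\partial_yS_{0,2}(y,0)+O(t^2)$. So $R/t$ is a unit of $\Q[[t,y]]$ which reduces to $-y^2b(y)$ at $t=0$. Thus $t/x'$ is a power series which reduces to $-1/b$. By \eqref{pants}, $G=tw$ is a power series with $G|_{t=0}=-F_0$.
\end{proof}

\subsection{Poles at $y_1-y_2=\alpha$}

Assume $\Delta\ne1$. Let $\alpha$ be a zero of $A$, of order $m$. Then $b$ has a double pole at $\alpha$ with coefficient $-m$. Its only double poles with positive coefficient are those on $2\pi i\Z$, where the coefficient is $1$.

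\begin{lemma}\label{zero}
The function $F_0$ has a pole along $y_{12}=\alpha$.
\end{lemma}

\begin{proof}
Only the terms $j=1,2$ are singular there. The coefficient of $(y_{12}-\alpha)^{-3}$ is
\[
2m\Big(\frac{b(y_{23}+\alpha)}{b(y_2+\alpha)}-\frac{b(y_{23})}{b(y_2)}\Big).
\]
Suppose it vanishes identically. Then $b(v+\alpha)=c\,b(v)$ for a constant $c$. Comparing the poles at $v=0$ gives $c=-m$. Comparing them at $v=\alpha$ shows that $b$ has a double pole at $2\alpha$ with the positive coefficient $m^2$. Hence $e^\alpha=\pm1$. This is impossible, because $\Delta(1)$ and $\Delta(-1)$ are odd integers.
\end{proof}

For non-zero framing we use a simple observation. Let $U$ be translation invariant, with at most a simple pole along $y_{12}=\alpha$ and residue $r(v)$, where $v=y_{23}$. Then
\begin{equation}\label{third}
\partial_1\partial_2\partial_3U=\frac{2\,r'(v)}{(y_{12}-\alpha)^3}+O\big((y_{12}-\alpha)^{-2}\big).
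\end{equation}
So $\partial_1\partial_2\partial_3U$ can be regular along this plane only if $r$ is constant.

\begin{lemma}\label{Cpole}
The function $\partial_1\partial_2\partial_3C$ has a pole along $y_{12}=\alpha$.
\end{lemma}

\begin{proof}
The residue of $C$ is
\begin{equation}\label{resC}
r(v)=m\big(\psi(v)-\psi(v+\alpha)\big).
\end{equation}
This has a pole at $v=0$ with residue $m(1+m)$, so it is not constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}\,\textup{(a),(b)}]
By Proposition~\ref{limit} and Lemmas~\ref{nopole} and \ref{zero}, the framing $0$ is not admissible. Suppose that two different non-zero framings $f,f'$ are admissible. The series $S_{0,3}$ does not depend on the framing, so
\[
\frac{F_f}{f}-\frac{F_{f'}}{f'}=\Big(\frac1f-\frac1{f'}\Big)\partial_1\partial_2\partial_3C
\]
has finite rank. This contradicts Lemmas~\ref{nopole} and \ref{Cpole}, and proves (a).

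Passing to the mirror image with the opposite framing replaces $(q,a)$ by $(q^{-1},a^{-1})$ in every $H_\lambda$. This preserves the rank. The $H_\lambda$ do not depend on the orientation of the knot. Hence, for an amphichiral knot, $f$ is admissible if and only if $-f$ is. Now (b) follows from (a).
\end{proof}

\subsection{A necessary condition}

\begin{proof}[Proof of Theorem~\ref{thmB}\,\textup{(c)}]
Let $f$ be admissible, so that $f\ne0$, and let $\mu=e^\alpha$ be a simple root of $\Delta$. By \eqref{loops} and \eqref{resC}, the function $C-fS_{0,3}$ has at most a simple pole along $y_{12}=\alpha$, with residue
\[
r(v)=\psi(v)-\psi(v+\alpha)-\frac{f\,\Theta(\alpha,0,-v)}{A'(\alpha)\,A(v)\,A(v+\alpha)} .
\]
By Proposition~\ref{limit}, Lemma~\ref{nopole} and \eqref{third}, this is constant. In particular its residue at $v=-\alpha$ vanishes. Since $A$ is even and $A(0)=1$, this says
\begin{equation}\label{cond}
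-2+\frac{f\,\Theta(\alpha,0,\alpha)}{A'(\alpha)^2}=0 .
\end{equation}

Now apply Proposition~\ref{KI} with $N=2$, zero framing and $\lambda=(n-1,0)$, and put $y=n\hbar$. Of the eight terms of $\frac16\sum S_{0,3}(y_i,y_j,y_k)$, two are constant. The other six are equal by symmetry, evenness and translation invariance. The series $S_{1,1}$ is constant. Dividing by the quantum dimension, we find
\[
J_n=\frac1{A(y)}\Big(1+\hbar\,\frac{\Theta(y,0,y)}{A(y)^2}+c\,\hbar+O(\hbar^2)\Big)
\]
with a constant $c$. Comparison with \eqref{MMR} gives $P_1(\mu)=\Theta(\alpha,0,\alpha)$. As $A'(\alpha)=\mu\Delta'(\mu)$, equation \eqref{cond} is the assertion.
\end{proof}

\subsection{Examples}

The figure-eight knot is amphichiral and has $\Delta=3-\mu-\mu^{-1}$. So Theorem~\ref{thmB}(b) applies. The poles responsible for the failure lie along $e^{y_1-y_2}=(3\pm\sqrt5)/2$.

For twist knots put $\nu=\mu+\mu^{-1}$. By \cite{Mas},
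\[
J_n(K_p)=\sum_{k\ge0}c_{p,k}\prod_{j=1}^k(1-\nu q^j+q^{2j}),
\]
where for $p>0$
\[
c_{p,k}=q^k\sum_{k=n_p\ge\dots\ge n_1\ge0}\;\prod_{i=1}^{p-1}q^{n_i(n_i+1)}\binom{n_{i+1}}{n_i}_{\!q}.
\]
At $q=1$ the summands are multinomial coefficients with sum $p^k$. In the resulting probability distribution, $n_i$ is binomial with parameters $k$ and $i/p$. To first order, the $q$-multinomial coefficient with parts $d_1,\dots,d_p$ is the ordinary one times $1+\frac\hbar2\sum_{i<j}d_id_j$. Taking expectations gives
\[
c_{p,k}=p^k\Big(1+\hbar\Big[k(k-1)\Big(\frac{(p-1)(2p-1)}{6p}+\frac{p-1}{4p}\Big)+kp\Big]+O(\hbar^2)\Big).
\]
Masbaum's formula for arbitrary $p\in\Z$ is a finite linear combination of the powers $q^{pl(l+1)}$, $0\le l\le k$, with coefficients independent of $p$. So each $\hbar$-coefficient of $c_{p,k}$ is a polynomial in $p$, and the expansion holds for negative $p$ too.

The product over $j$ equals $(2-\nu)^k\big(1+\frac\hbar2k(k+1)+O(\hbar^2)\big)$. With $z=p(2-\nu)$, summation over $k$ yields
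\[
\Delta=1-z,\qquad P_1=\frac{(4p-1)(p+1)}{6p}\,z^2+(p+1)\,z(1-z).
\]
At the roots of $\Delta$ we have $z=1$ and $(\mu\Delta')^2=p^2(\nu^2-4)=1-4p$. In particular the roots are simple. Theorem~\ref{thmB}(c) becomes
\begin{equation}\label{twist}
(p+1)\,f=-12\,p .
\end{equation}
This has an integer solution only if $p+1$ divides $12$. Together with Theorem~\ref{thmB}(b) and Lemma~\ref{rank}, this proves Corollary~\ref{cor}.

The trefoil provides a check. For $p=1$, equation \eqref{twist} gives $f=-6$. For this chirality it is the framing induced by the torus on which the knot lies, the one in which the recursion of \cite{BEM} is formulated.

\section{Conclusion and outlook}

The coloured HOMFLY-PT amplitudes of every knot are determined from its Kontsevich integral by the exchange identity \eqref{exch}. For non-zero framing they satisfy the loop equations. In general they do not satisfy topological recursion without blobs. The obstruction appears in the first amplitude that the recursion is asked to compute, and for the simplest hyperbolic knot.

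Torus knots escape it in one framing. There the two-loop series must cancel the poles of $\partial_1\partial_2\partial_3C$, a function built from the Alexander polynomial alone. This fits March\'e's description \cite{Mar} of their Kontsevich integral by trees of wheels.

Three limitations should be stated.
\begin{enumerate}
\item[(a)] Theorem~\ref{thmA} is a statement about formal series in $t$. We have not continued the amplitudes to the whole augmentation curve.
\item[(b)] Theorem~\ref{thmB} does not classify the knots with an admissible framing. It says nothing when $\Delta=1$. It leaves one candidate framing for each of the ten hyperbolic twist knots with $p+1$ dividing $12$, for example $f=-8$ for $5_2$.
\item[(c)] We do not address the closed-string part of the proposal of \cite{AV}.
\end{enumerate}

Lemma~\ref{rank} does not exclude residues at points which move with the arguments. Such residues produce the blobs of the quartic Kontsevich model \cite{HW}. It would be interesting to find a recursion of that type for hyperbolic knots, with additional residues along the polar curves of the annulus amplitude.

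\end{document}
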